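\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{xcolor,mdframed}
\usepackage[colorlinks,citecolor=blue,linkcolor=purple]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opton}{\mathrm{OPT}_{\mathrm{on}}}
\newmdenv[hidealllines=true,backgroundcolor=gray!15,skipabove=8pt,skipbelow=8pt]{result}
\newmdenv[skipabove=8pt,skipbelow=8pt]{question}

\title{Approximating Optimum Online for Matching\\ with General Vertex Arrivals}
\author{Claude}
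\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Bayesian max-weight matching in a general graph whose vertices all arrive online. An arriving vertex reveals random weights to its earlier neighbors, and either takes one of them or waits to be taken later. Against the offline optimum, the best possible ratio is $1/2$. Against the optimal online algorithm, ratios above $1/2$ have been known for bipartite graphs in which one side is present from the start.

We give a polynomial-time $(3/5-\eps)$-approximation to the optimal online algorithm in all graphs. For bipartite graphs in which both sides arrive online, the ratio improves to $0.659-\eps$. Both guarantees hold against the natural LP relaxation, for which no ratio above $2/3$ is possible in general graphs. The same algorithm rounds arbitrary fractional matchings online under general vertex arrivals with these ratios. The earlier bound for this task, in bipartite graphs, was $0.527$.

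Matching two vertices makes their availabilities positively correlated, so the negative dependence behind the one-sided results is lost. Following an idea of Braun, Kesselheim, Pollner and Saberi for capacitated allocation, we allow positive correlation and bound it by induction in terms of the LP solution. Our bound controls the probability that an arbitrary set of vertices is entirely matched.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

In \emph{Bayesian matching with general vertex arrivals}, the vertices $1,\dots,n$ of a graph arrive in a known order. When vertex $t$ arrives, the weights of its edges to earlier vertices are drawn from a known distribution, independently of the past. We may then match $t$ irrevocably to an earlier unmatched neighbor. If we do not, $t$ stays in the market, and a later vertex may be matched to it. The objective is the expected weight of the final matching.

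This model describes markets with no fixed supply side. In ride pooling, a new passenger can join someone who is waiting or can wait for a partner. The same holds for a new pair in a kidney exchange, and for a new player on a game server. Even in a two-sided market, drivers and riders both appear over time.

Ezra, Feldman, Gravin and Tang \cite{EFGT20} gave an algorithm for this model that earns $1/2$ of the expected offline optimum. That ratio is optimal already for a star \cite{KS78}. The obstacle there is the benchmark's knowledge of the future, so the bound says little about the limits of efficient computation. To isolate those limits, Papadimitriou, Pollner, Saberi and Wajc \cite{PPSW21} studied approximation of the \emph{optimal online algorithm}, which has unlimited running time but no foresight. Guarantees of this kind are now called \emph{philosopher inequalities}.

For bipartite graphs with one side present from the start, approximating this benchmark within some constant factor is PSPACE-hard, but ratio $0.51$ is achievable \cite{PPSW21}. Later work raised the ratio to $0.52$ \cite{SW21}, $1-1/\e$ \cite{BDL22}, $0.652$ \cite{NSW23} and $0.678$ \cite{BDPSW25}. The division into offline and online vertices is central to this line of work. For general vertex arrivals in general graphs, we know of no guarantee beyond the $1/2$ inherited from \cite{EFGT20}.

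\begin{question}
\emph{Can an efficient algorithm beat $1/2$ against the optimal online algorithm when every vertex arrives online and the graph is arbitrary?}
\end{question}

We show that it can, by a sizable margin.

\begin{result}
\begin{thm}\label{thm:general}
For every $\eps>0$, Bayesian matching with general vertex arrivals admits a $(3/5-\eps)$-approximation to the optimal online algorithm. The running time is polynomial in the input size and $1/\eps$.
\end{thm}
\end{result}

The weights revealed by a single vertex may be arbitrarily correlated. The guarantee holds edge by edge against an LP relaxation, whose integrality gap rules out any ratio above $2/3$ (Observation~\ref{obs:gap}). With different parameters, the same algorithm does better in two-sided markets.

\begin{result}
\begin{thm}\label{thm:bipartite}
If the graph is bipartite, with the vertices of the two sides arriving in any known interleaved order, the ratio in Theorem~\ref{thm:general} improves to $0.659-\eps$.
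\end{thm}
\end{result}

\subsection{Our Techniques}

Our starting point is the work of Braun, Kesselheim, Pollner and Saberi \cite{BKPS24} on capacitated allocation. In their problem one arrival can take several offline vertices, which forces positive correlation among those vertices. They make no attempt to remove it. They hold every allocation probability at a fixed fraction of its LP value, and prove by induction over the arrivals that the correlation stays below an explicit function of the LP solution. We carry this idea over to general graphs. Their bound concerns two offline vertices being free together. Ours concerns any number of vertices being matched together, and it must survive the addition of a new vertex in each step.

\paragraph{LP relaxation.}
We use the LP of \cite{PPSW21,TT22}, with the obvious change that a vertex's own match on arrival counts toward its \emph{load}. The load $y_u$ of $u$ is the LP mass on the edges at $u$ seen so far. An online algorithm cannot anticipate the next arrival. Hence, whatever weights that arrival reveals, the LP may assign it to $u$ with conditional probability at most $1-y_u$.

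We want to match each edge with $c$ times its LP probability. Then $u$ is matched with probability $cy_u$, and this information alone cannot give $c>1/2$. Indeed, an arrival may spread one unit of mass over $k$ neighbors of load $1-1/k$. If they were always matched together, a free one would exist with probability about $1-c$, whereas we need probability $c$.

\paragraph{An algorithm with two caps.}
We restrict what an arrival may do in \emph{every} state of the market. An \emph{individual cap} limits the probability that it takes a given neighbor. This protects the vertices that are already waiting. A \emph{total cap} limits the probability that it is matched at all. This protects the arriving vertex, which later arrivals may need. The matching probabilities achievable under these caps form a polymatroid, and we show that it contains $c$ times the LP solution.

\paragraph{Analyzing the algorithm.}
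The heart of the proof is the invariant
\begin{equation}\label{eq:intro}
\Pr[\text{all vertices of $S$ are matched}]\;\le\; c\prod_{u\in S}\frac{1+y_u}{2}
\qquad\text{for every nonempty set $S$.}
\end{equation}
The product comes from the caps. The leading factor $c$ comes from one distinguished member of $S$, for which we use its actual matching probability. In the example above, \eqref{eq:intro} lowers the probability that all $k$ neighbors are matched from about $c$ to at most $c\,\e^{-1/2}$.

The delicate step is to prove \eqref{eq:intro} when $S$ contains both the arriving vertex and some of its neighbors, since one edge can then match two members of $S$. If little LP capacity remains in $S$, the matching probability of the arriving vertex already gives the bound. Otherwise, some member of $S$ has ample capacity left compared with its edge to the arriving vertex, and we make it the distinguished member.

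Three further ingredients have precedents. Individual caps of our form, and product bounds on the probability that a set is fully matched, appear in \cite{BDL22}. Choosing among correlated candidates by means of a condition on all subsets is used for online rounding in \cite{NSW23}. Bounding a truncated sum through a purely analytical use of pivotal sampling is an idea of \cite{BDPSW25}.

\subsection{General Graphs Lack Negative Correlation}

In the one-sided model, the analysis of \cite{BDL22} bounds the probability that a set $S$ of offline vertices is fully matched by $\prod_{u\in S}y_u$. In a general graph, a single edge violates this bound. The same example shows that the factors in \eqref{eq:intro} have the best possible slope.

\begin{obs}\label{obs:correlation}
For every $y\in(0,1]$ there is an instance with two vertices, and an optimal LP solution giving both load $y$, such that matching each edge with $c$ times its LP probability leaves both vertices matched with probability $cy$. In particular, the factors $(1+y_u)/2$ in \eqref{eq:intro} cannot be replaced by $1-s(1-y_u)$ for any $s>1/2$.
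\end{obs}

Odd cycles also limit the relaxation itself.

\begin{obs}\label{obs:gap}
There is an instance on which the optimal online algorithm earns $2/3$ of the LP optimum.
\end{obs}

Both observations are proved in Appendix~\ref{app:examples}.

\subsection{Interlude on a Special Case: Online Rounding}

Suppose that the input is a fractional matching $x$, that is, a nonnegative vector with total at most one at each vertex. It is fixed in advance but hidden, and each arriving vertex reveals the values on its edges to earlier vertices. An \emph{online rounding scheme} with ratio $c$ must build a matching that contains each edge $e$ with probability at least $cx_e$.

Ratio $1/2$ follows from the method of \cite{EFGT20}. Saberi and Wajc \cite{SW21} obtained $0.527$ in bipartite graphs, and used it to beat the greedy algorithm for online edge coloring. Our algorithm never consults the future part of the LP solution, so it applies here as well.

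\begin{result}
\begin{thm}\label{thm:rounding}
Under general vertex arrivals, there is a polynomial-time online rounding scheme with ratio $3/5-\eps$ for general graphs, and one with ratio $0.659-\eps$ for bipartite graphs.
\end{thm}
\end{result}

For general graphs, a triangle shows that no scheme can exceed $2/3$.

\subsection{Additional Related Work}

Without distributional information, general vertex arrivals have been studied for unweighted matching. Wang and Wong \cite{WW15} beat $1/2$ with a fractional algorithm. Gamlath et al.\ \cite{GKMSW19} then did so with an integral one, by rounding a specific fractional algorithm. For Bayesian matching with \emph{edge} arrivals, guarantees against the offline optimum are obtained from online contention resolution schemes \cite{EFGT20,MMG23,ANN26}. The survey \cite{HTW24} compares these arrival models.

The optimal online algorithm has also served as the benchmark for laminar and graphic matroids \cite{ANSS19,DP24}, capacitated allocation \cite{BKPS24}, buyers with submodular valuations \cite{STW25}, and divisible items \cite{OSS26}. In the allocation problems on this list, an arriving agent never becomes a resource for later agents.

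\subsection{Paper Organization}

Section~\ref{sec:prelim} defines the problem and collects the tools we use. Section~\ref{sec:algorithm} describes the algorithm, assuming that certain expectations are known exactly, and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:sampling} replaces the expectations by sample averages and completes the proofs of Theorems~\ref{thm:general}, \ref{thm:bipartite} and~\ref{thm:rounding}. Section~\ref{sec:conclusion} lists open questions. The appendices contain the examples and a few short deferred proofs.

\section{Formal Problem Statement and Preliminaries}\label{sec:prelim}

For a vector $a$ and a set $S$ of its coordinates, we write $a(S)=\sum_{u\in S}a_u$.

\paragraph{Problem definition.}
We are given a graph $G$ on $[n]$, whose vertices arrive in the order $1,\dots,n$. Vertex $t$ independently draws a \emph{type} $j$ from a list of at most $k$ types. Type $j$ has probability $p_{t,j}>0$, and it assigns a weight $w_{u,t,j}\ge0$ to each edge $ut$ with $u<t$. All these numbers are rational and are listed in the input.

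Let $F_t\subseteq[t-1]$ be the set of vertices that are \emph{free}, meaning unmatched, just before $t$ arrives. After seeing the type of $t$, an algorithm has two options. It can match $t$ to a neighbor $u\in F_t$, so that $F_{t+1}=F_t\setminus\{u\}$. Or it can let $t$ wait, so that $F_{t+1}=F_t\cup\{t\}$. The value of the optimal online algorithm is $\opton=V_1(\emptyset)$, where $V_{n+1}\equiv0$ and
\[
V_t(F)=\sum_j p_{t,j}\max\Big\{V_{t+1}(F\cup\{t\}),\ \max_{u\in F,\ ut\in E(G)}\big(w_{u,t,j}+V_{t+1}(F\setminus\{u\})\big)\Big\}.
\]
An online algorithm is a \emph{$c$-approximation} if its expected weight is at least $c\cdot\opton$ on every instance. The one-sided model is the special case in which the offline side arrives first, so the hardness result of \cite{PPSW21} applies.

\paragraph{LP relaxation.}
There is a variable $x_{u,t,j}$ for each edge $ut$ with $u<t$ and each type $j$ of $t$. For non-edges we set $x_{u,t,j}=0$. Write $x_{u,t}=\sum_jx_{u,t,j}$. For $u<t$, the \emph{load} of $u$ before step $t$ is
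\[
y_{u,t}=\sum_{v<u}x_{v,u}+\sum_{u<t'<t}x_{u,t'}.
\]
The relaxation is
\begin{align}
\max\quad&\sum_{u,t,j}w_{u,t,j}\,x_{u,t,j}\tag{LP}\label{LP}\\
\text{s.t.}\quad&\sum_{u<t}x_{u,t,j}\le p_{t,j}&&\text{for all }t,j,\label{eq:arrival}\\
&0\le x_{u,t,j}\le p_{t,j}\,(1-y_{u,t})&&\text{for all }u<t\text{ and }j.\label{eq:online}
\end{align}
Summing the constraints over $j$ gives $\sum_{u<t}x_{u,t}\le1$ and $x_{u,t}\le1-y_{u,t}$. Hence all loads lie in $[0,1]$.

\begin{obs}\label{obs:relax}
The optimum of \eqref{LP} is at least $\opton$.
\end{obs}

The proof is the usual one and appears in Appendix~\ref{app:deferred}.

\subsection{Pivotal Sampling and Polymatroids}

We use two classical results. The first is needed only in the analysis.

\begin{thm}[Pivotal sampling \cite{Sri01,GKPS06}]\label{thm:pivotal}
For every finite set $S$ and every $a\in[0,1]^S$, there is a random set $I\subseteq S$ such that
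\begin{enumerate}
\item[\textup{(P1)}] $\Pr[u\in I]=a_u$ for all $u\in S$;
\item[\textup{(P2)}] $|I|\ge\lfloor a(S)\rfloor$ with probability one;
\item[\textup{(P3)}] $\Pr[I\cap T=\emptyset]\le\prod_{u\in T}(1-a_u)$ for all $T\subseteq S$.
\end{enumerate}
\end{thm}

\begin{thm}[Polymatroid decomposition \cite{Edm70,GLS88}]\label{thm:polymatroid}
Let $g:2^U\to\mathbb{R}_{\ge0}$ be nondecreasing and submodular, with $g(\emptyset)=0$. Suppose that $z\in\mathbb{R}^U_{\ge0}$ satisfies $z(S)\le g(S)$ for all $S\subseteq U$. Then there is a distribution $\mu$ on at most $|U|+1$ linear orders of $U$ such that
\[
z_u\le\E_{\prec\sim\mu}\big[g(\{v:v\preceq u\})-g(\{v:v\prec u\})\big]\qquad\text{for all }u\in U.
\]
Given rational data and a value oracle for $g$, one can test the hypothesis and compute $\mu$ in polynomial time.
\end{thm}

\section{The Algorithm: Rounding under Two Caps}\label{sec:algorithm}

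The algorithm has a target ratio $c$, a constant $\theta$ that sets the individual caps, and a function $B$ that sets the total cap. A further constant $s$ appears only in the analysis. We use the following values.

\begin{center}
\begin{tabular}{lcccc}
\toprule
&$c$&$\theta$&$B(z)$&$s$\\
\midrule
general graphs&$3/5$&$5/6$&$3z/(2+z)$&$1/2$\\
bipartite graphs&$0.659$&$1$&$1-c\,(1-z)$&$c$\\
\bottomrule
\end{tabular}
\end{center}

In both rows, $c\le\theta\le1$ and $0<s\le1$. The function $B:[0,1]\to[0,1]$ is concave, nondecreasing, and positive on $(0,1]$. We need one more property, which is verified in Appendix~\ref{app:deferred}.

\begin{fact}\label{fact:parameters}
In both rows, $B(z)\,(1-c\,\e^{-s\theta z})\ge cz$ for all $z\in[0,1]$.
\end{fact}

Fix a feasible solution $x$ of \eqref{LP}, a vertex $t$, and a type $j$ of $t$. Let $U=\{u<t:x_{u,t,j}>0\}$. For $u\in U$, put
\begin{equation}\label{eq:caps}
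m_u=\frac{x_{u,t,j}}{p_{t,j}},\qquad r_u=\frac{\theta\,m_u}{1-y_{u,t}},\qquad\text{and let}\qquad\beta=B(m(U)).
\end{equation}
Constraints \eqref{eq:arrival} and \eqref{eq:online} say that $m(U)\le1$ and $m_u\le1-y_{u,t}$. The numbers $r_u$ are the individual caps, and $\beta$ is the total cap.

\begin{defn}\label{def:rule}
A \emph{rule} for $(t,j)$ specifies, for every $F\subseteq[t-1]$ and $u\in U$, the probability $\varphi_u(F)$ of matching $t$ to $u$ when $t$ has type $j$ and $F_t=F$. It must satisfy, for every $F$,
\[
0\le\varphi_u(F)\le r_u\cdot\ind[u\in F]\qquad\text{and}\qquad\sum_{u\in U}\varphi_u(F)\le\beta .
\]
With the remaining probability, $t$ waits. Given the rules for all earlier steps, the rule is \emph{safe} if $\E[\varphi_u(F_t)]\le c\,m_u$ for all $u\in U$.
\end{defn}

Each linear order $\prec$ on $U$ defines a rule. It scans the free neighbors in order, and gives each its individual cap until the total cap is used up:
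\[
\varphi^\prec_u(F)=\min\big\{\beta,\ r(\{v\in U\cap F:v\preceq u\})\big\}-\min\big\{\beta,\ r(\{v\in U\cap F:v\prec u\})\big\}.
\]
Averages of rules are rules. Multiplying each $\varphi_u$ by a constant in $[0,1]$ also preserves the caps. Algorithm~\ref{alg:main} uses these two operations to give every edge exactly its target probability.

\begin{algorithm}[H]
\caption{Capped rounding of a feasible solution $x$ of \eqref{LP}}\label{alg:main}
\begin{algorithmic}[1]
\For{$t=1,\dots,n$}
\For{each type $j$ of $t$}
\State Define $U$, $m$, $r$ and $\beta$ by \eqref{eq:caps}.
\State\label{line:find} Find a distribution $\mu$ on orders of $U$, and $\lambda\in[0,1]^U$, such that
\Statex \hspace{2.2cm}$\lambda_u\cdot\E_{\prec\sim\mu}\,\E[\varphi_u^\prec(F_t)]=c\,m_u$ for all $u\in U$.
\State Let the rule for $(t,j)$ be $\varphi_u(F)=\lambda_u\cdot\E_{\prec\sim\mu}[\varphi_u^\prec(F)]$.
\EndFor
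\State Observe the type $j$ of $t$, and apply the rule for $(t,j)$ to the current free set.
\EndFor
\end{algorithmic}
\end{algorithm}

The inner expectation in Line~\ref{line:find} is over the distribution of $F_t$ generated by the rules for steps $1,\dots,t-1$. Thus the rules do not depend on the realized run. Since $\beta\le1$ and only free vertices are ever chosen, the output is a matching. What needs proof is that Line~\ref{line:find} always has a solution.

\section{Analysis: Reaching a \texorpdfstring{$3/5$}{3/5}-Approximation}\label{sec:analysis}

We treat the two rows of parameters together. When the second row is used, we assume that $G$ is bipartite and fix a bipartition.

\begin{thm}\label{thm:exact}
Line~\ref{line:find} of Algorithm~\ref{alg:main} always has a solution. Consequently, for all $u,t,j$,
\[
\Pr[t\text{ has type }j\text{ and is matched to }u\text{ on arrival}]=c\cdot x_{u,t,j}.
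\]
\end{thm}

\paragraph{Outline.}
We first state the correlation bound, Lemma~\ref{lem:correlation}. In Section~\ref{sec:supply} we deduce that every set of neighbors offers enough availability under the caps, which gives Theorem~\ref{thm:exact}. In Section~\ref{sec:correlation} we prove the correlation bound. The lemmas hold for all safe rules, not only for those of Algorithm~\ref{alg:main}. This will let us tolerate sampling errors in Section~\ref{sec:sampling}.

\paragraph{Notation.}
Define
\[
Y(y)=1-s\,(1-y),
\]
and note that $y\le Y(y)\le1$ for $y\in[0,1]$. With the general parameters, call every set of vertices \emph{relevant}. With the bipartite parameters, call a set relevant if it lies within one side of the bipartition. In both cases, subsets of relevant sets are relevant, and the neighborhood of any vertex is relevant.

The type of a vertex is independent of the free set it meets. Therefore a safe rule for $(t,j)$ matches $t$ to $u$ with overall probability at most $p_{t,j}\cdot c\,m_u=c\,x_{u,t,j}$. Summing over the edges at a vertex gives the following.

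\begin{obs}\label{obs:marginal}
If all rules before step $t$ are safe, then $\Pr[u\notin F_t]\le c\,y_{u,t}$ for every $u<t$.
\end{obs}

\begin{lemma}[Correlation bound]\label{lem:correlation}
If all rules before step $t$ are safe, then every nonempty relevant set $S\subseteq[t-1]$ satisfies
\[
\Pr[S\cap F_t=\emptyset]\le c\prod_{u\in S}Y(y_{u,t}).
\]
\end{lemma}

\subsection{The Correlation Bound implies Theorem~\ref{thm:exact}}\label{sec:supply}

Fix $(t,j)$ and use the notation of \eqref{eq:caps}. For $S\subseteq U$, let
\[
g(S)=\E\big[\min\{\beta,\ r(S\cap F_t)\}\big].
\]
This is the largest probability with which a rule for $(t,j)$ can match $t$ into $S$.

\begin{lemma}\label{lem:supply}
If all rules before step $t$ are safe, then $g(S)\ge c\,m(S)$ for every $S\subseteq U$.
\end{lemma}

\begin{proof}
We may assume $S\ne\emptyset$, so $\beta>0$. Write $\rho_u=1-y_{u,t}$, and recall that $\rho_u\ge m_u$. Let $a_u=\min\{1,r_u/\beta\}$. Then
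\begin{equation}\label{eq:truncate}
g(S)\ge\beta\cdot\E\big[\min\{1,\ a(S\cap F_t)\}\big].
\end{equation}

\emph{Case 1: $a(S)\le1$.} The truncation in \eqref{eq:truncate} has no effect, so
\[
g(S)\ge\sum_{u\in S}\min\{\beta,r_u\}\Pr[u\in F_t].
\]
By Observation~\ref{obs:marginal}, $\Pr[u\in F_t]\ge1-c(1-\rho_u)\ge\rho_u$. Hence $r_u\Pr[u\in F_t]\ge\theta m_u\ge c\,m_u$. Moreover, $\beta\ge B(m_u)$ and $1-\rho_u\le1-m_u\le\e^{-s\theta m_u}$. So Fact~\ref{fact:parameters} gives
\[
\beta\Pr[u\in F_t]\ge B(m_u)\,(1-c\,\e^{-s\theta m_u})\ge c\,m_u .
\]
Each summand is therefore at least $c\,m_u$.

\emph{Case 2: $a(S)>1$.} Draw $I\subseteq S$ as in Theorem~\ref{thm:pivotal}, with marginals $a$ and independently of $F_t$. For every fixed $F$, (P1) and the union bound give $\Pr[I\cap F\ne\emptyset]\le\min\{1,a(S\cap F)\}$. By (P2), $I$ is nonempty. It is relevant because it consists of neighbors of $t$. Thus \eqref{eq:truncate} and Lemma~\ref{lem:correlation} yield
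\[
g(S)\ge\beta\Big(1-c\cdot\E\Big[\prod_{u\in I}(1-s\rho_u)\Big]\Big).
\]
The product equals $\prod_{u\in S}\big((1-s\rho_u)+s\rho_u\ind[u\notin I]\big)$. Its expansion has nonnegative coefficients, so we may apply (P3) to each term:
\[
\E\Big[\prod_{u\in I}(1-s\rho_u)\Big]\le\prod_{u\in S}(1-s\rho_ua_u)\le\e^{-s\theta\,m(S)}.
\]
The second inequality uses $\rho_ua_u=\min\{\rho_u,\ \theta m_u/\beta\}\ge\theta m_u$. Finally, $\beta\ge B(m(S))$, and Fact~\ref{fact:parameters} gives $g(S)\ge c\,m(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We use induction on $t$. If Line~\ref{line:find} had a solution in all earlier steps, then all earlier rules are safe. The function $g$ is an average of truncated nonnegative linear functions. It is therefore nondecreasing and submodular, with $g(\emptyset)=0$. For every order $\prec$,
\[
\E[\varphi_u^\prec(F_t)]=g(\{v:v\preceq u\})-g(\{v:v\prec u\}).
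\]
By Lemma~\ref{lem:supply}, Theorem~\ref{thm:polymatroid} applies to the vector $c\,m$. It gives a distribution $\mu$ with $\E_{\prec\sim\mu}\E[\varphi_u^\prec(F_t)]\ge c\,m_u$ for all $u\in U$. We choose $\lambda_u\in[0,1]$ to make this an equality. The type of $t$ is independent of $F_t$, so the probability in the theorem is $p_{t,j}\cdot c\,m_u=c\,x_{u,t,j}$.
\end{proof}

\subsection{Bounding the Correlation: Proof of Lemma~\ref{lem:correlation}}\label{sec:correlation}

\subsubsection{The effect of one deletion}

We begin with a general statement about deleting at most one element from a random set. It shows how the leading factor $c$ is preserved. The deletion probabilities may depend on the set in any way, subject to individual caps.

\begin{lemma}\label{lem:deletion}
Let $F$ be a random set, let $S$ be a nonempty finite set, and let $Y_u,\pi_u\in[0,1]$ for $u\in S$. Assume that
\[
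\Pr[T\cap F=\emptyset]\le c\prod_{u\in T}Y_u\qquad\text{for all nonempty }T\subseteq S.
\]
Let $F'$ be obtained from $F$ by deleting at most one element. Assume that, given $F$, each $u\in S\cap F$ is deleted with probability at most $\pi_u$. Put $\widetilde Y_u=Y_u+\pi_u(1-Y_u)$. If $v\in S$ and $Z\ge\widetilde Y_v$ satisfy $\Pr[v\notin F']\le cZ$, then
\[
\Pr[S\cap F'=\emptyset]\le cZ\prod_{u\in S\setminus\{v\}}\widetilde Y_u .
\]
\end{lemma}

\begin{proof}
Let $K\subseteq S\setminus\{v\}$ contain each $u$ with probability $1-\pi_u$, independently of the other elements and of $(F,F')$. We claim that
\begin{equation}\label{eq:keep}
\Pr[S\cap F'=\emptyset]\le\Pr[v\notin F'\text{ and }K\cap F=\emptyset].
\end{equation}
To see this, condition on $F$ and consider four cases.
\begin{itemize}
\item If $S\cap F=\emptyset$, both sides equal one.
\item If $S\cap F=\{v\}$, both sides equal the probability that $v$ is deleted.
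\item If $S\cap F=\{u\}$ with $u\ne v$, the left side is at most $\pi_u$, and the right side is $\Pr[u\notin K]=\pi_u$.
\item If $|S\cap F|\ge2$, the left side is zero.
\end{itemize}

Now condition on $K$ instead. If $K=\emptyset$, the right side of \eqref{eq:keep} is $\Pr[v\notin F']\le cZ$. If $K\ne\emptyset$, write $h(T)=\Pr[T\cap F=\emptyset]$. The right side is then at most
\begin{align*}
h(K\cup\{v\})+\pi_v\big(h(K)-h(K\cup\{v\})\big)&=(1-\pi_v)\,h(K\cup\{v\})+\pi_v\,h(K)\\
&\le c\,\widetilde Y_v\prod_{u\in K}Y_u .
\end{align*}
In both cases it is at most $cZ\prod_{u\in K}Y_u$. The lemma follows because $\E[\prod_{u\in K}Y_u]=\prod_{u\in S\setminus\{v\}}\widetilde Y_u$.
\end{proof}

\subsubsection{Setting up the induction}

Lemma~\ref{lem:correlation} is vacuous for $t=1$. Assume that it holds for $t$, and that all rules up to and including step $t$ are safe. We prove it for $t+1$. For $u<t$, abbreviate
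\[
x_u=x_{u,t},\qquad y_u=y_{u,t},\qquad Y_u=Y(y_u),\qquad Y'_u=Y(y_u+x_u)=Y_u+s\,x_u .
\]
Let $b=\sum_{u<t}x_u$. After step $t$, vertex $u<t$ has load $y_u+x_u$, and vertex $t$ has load $b$.

Let $\Phi_u(F)$ be the probability that $t$ is matched to $u$ given $F_t=F$, averaged over the type of $t$. Averaging Definition~\ref{def:rule} over types gives
\begin{equation}\label{eq:averaged}
\Phi_u(F)\le\frac{\theta x_u}{1-y_u},\qquad\sum_{u<t}\Phi_u(F)\le B(b),\qquad\E[\Phi_u(F_t)]\le c\,x_u .
\end{equation}
The middle inequality is Jensen's inequality: $B$ is concave, and the mean of $m(U)$ over the types of $t$ is $b$. Here and below, a fraction with numerator $x_u=0$ is read as zero.

\subsubsection{Sets that avoid the arriving vertex}

Let $S\subseteq[t-1]$ be nonempty and relevant. We apply Lemma~\ref{lem:deletion} with $F=F_t$, $F'=F_{t+1}\setminus\{t\}$ and $\pi_u=\theta x_u/(1-y_u)\le1$. Then
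\[
\widetilde Y_u=Y_u+s\theta x_u\le Y'_u .
\]
Take any $v\in S$ and let $Z=Y'_v$. By Observation~\ref{obs:marginal}, $\Pr[v\notin F']\le c\,(y_v+x_v)\le cZ$. The lemma gives $\Pr[S\cap F_{t+1}=\emptyset]\le c\prod_{u\in S}Y'_u$, as required.

\subsubsection{Sets that contain the arriving vertex}

Let $S\subseteq[t-1]$ be such that $S\cup\{t\}$ is relevant. We must show that
\begin{equation}\label{eq:goal}
J:=\Pr[t\text{ is matched on arrival and }S\cap F_{t+1}=\emptyset]\ \le\ c\,Y(b)\prod_{u\in S}Y'_u .
\end{equation}
By \eqref{eq:averaged}, $J\le cb$. This proves \eqref{eq:goal} if $S=\emptyset$ or $b=0$, so we assume $S\ne\emptyset$ and $b>0$.

\paragraph{Bipartite graphs.}
The set $S$ lies on the same side as $t$, so step $t$ does not affect it, and $Y'_u=Y_u$ for $u\in S$. The total cap gives $J\le B(b)\Pr[S\cap F_t=\emptyset]$. For the bipartite parameters $B(b)=Y(b)$, so \eqref{eq:goal} follows from the induction hypothesis.

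\paragraph{General graphs.}
Now $Y(y)=(1+y)/2$. Let $\rho'_u=1-y_u-x_u$ be the capacity left at $u$ after step $t$, so that $Y'_u=1-\rho'_u/2$.

Suppose first that $\rho'(S)\le1-b$. Then $\prod_{u\in S}Y'_u\ge1-\rho'(S)/2\ge Y(b)$. Since $Y(b)^2=(1+b)^2/4\ge b$, the bound $J\le cb$ implies \eqref{eq:goal}.

From now on, suppose that $\rho'(S)>1-b$. Since $x(S)\le b$, there is a vertex $v\in S$ with
\begin{equation}\label{eq:distinguished}
\rho'_v\ge\frac{1-b}{b}\,x_v .
\end{equation}This is our distinguished vertex. Write
\[
\beta=B(b)=\frac{3b}{2+b}\qquad\text{and}\qquad L=\ln\frac{Y(b)}{\beta}=\ln\frac{(1+b)(2+b)}{6b}.
\]
The number $L$ measures the slack between the total cap and the factor that $t$ contributes to \eqref{eq:goal}. We will share this slack among the vertices of $S$ in proportion to $x_u$. The following elementary estimates are proved in Appendix~\ref{app:deferred}.

\begin{claim}\label{claim:numeric}
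For $b\in(0,1]$, we have $L\ge\dfrac{1-b}{3(1+b)}\ge0$ and $L\ge\dfrac{10-13b}{18}$.
\end{claim}

\paragraph{Step 1: Factoring out the total cap.}
Obtain $F''$ from $F_t$ by deleting at most one element, where $u$ is deleted with probability $\Phi_u(F_t)/\beta$. This is well defined by \eqref{eq:averaged}. We have
\begin{equation}\label{eq:factor}
J\le\beta\cdot\Pr[S\cap F''=\emptyset].
\end{equation}
Indeed, condition on $F_t$. If $S\cap F_t=\emptyset$, the left side is at most $\beta$ and the right side equals $\beta$. If $S\cap F_t=\{u\}$, both sides equal $\Phi_u(F_t)$. Otherwise, both sides are zero.

We will apply Lemma~\ref{lem:deletion} to $F_t$ and $F''$, with $\pi_u=\min\{1,\ \theta x_u/(\beta(1-y_u))\}$.

\paragraph{Step 2: Bounding each factor $\widetilde Y_u$.}
For $u\in S$,
\[
\widetilde Y_u\le Y_u+\frac{\theta x_u}{2\beta}=Y'_u+\frac{x_u}{2}\Big(\frac\theta\beta-1\Big)=Y'_u+\frac{x_u}{2b}\cdot\frac{10-13b}{18}.
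\]
Claim~\ref{claim:numeric} and $Y'_u\ge1/2$ now give
\begin{equation}\label{eq:ordinary}
\widetilde Y_u\le Y'_u\Big(1+\frac{Lx_u}{b}\Big)\le Y'_u\,\e^{Lx_u/b}.
\end{equation}

\paragraph{Step 3: Bounding the distinguished vertex.}
By Observation~\ref{obs:marginal} and \eqref{eq:averaged},
\[
\Pr[v\notin F'']\le c\Big(y_v+\frac{x_v}{\beta}\Big)=c\,(1-\rho'_v+\xi),\qquad\text{where }\ \xi=\Big(\frac1\beta-1\Big)x_v=\frac{2(1-b)}{3b}\,x_v .
\]
Inequality \eqref{eq:distinguished} says that $\rho'_v\ge3\xi/2$. Since $x_v\le b$, we also have $\xi\le2(1-b)/3<1$, and hence $4-3\xi\ge2(1+b)$.

The function $\rho\mapsto(1-\rho+\xi)/(1-\rho/2)$ is decreasing on $[0,1]$, because its derivative has the sign of $\xi-1$. Therefore
\[
\frac{1-\rho'_v+\xi}{Y'_v}\le\frac{1-\xi/2}{1-3\xi/4}=1+\frac{\xi}{4-3\xi}\le1+\frac{x_v}{b}\cdot\frac{1-b}{3(1+b)}\le\e^{Lx_v/b},
\]
where the last step uses Claim~\ref{claim:numeric}. Thus $Z=Y'_v\,\e^{Lx_v/b}$ satisfies $\Pr[v\notin F'']\le cZ$. It also satisfies $Z\ge\widetilde Y_v$, by \eqref{eq:ordinary}.

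\paragraph{Step 4: Combining the bounds.}
By \eqref{eq:factor}, Lemma~\ref{lem:deletion} and \eqref{eq:ordinary},
\[
J\le\beta\,c\,\e^{L\,x(S)/b}\prod_{u\in S}Y'_u\le c\,\beta\,\e^{L}\prod_{u\in S}Y'_u=c\,Y(b)\prod_{u\in S}Y'_u .
\]
This proves \eqref{eq:goal} and completes the proof of Lemma~\ref{lem:correlation}.\qed

\section{Analyzing the Sample-based Algorithm}\label{sec:sampling}

Algorithm~\ref{alg:main} uses the distribution of $F_t$, which may have exponential support. We now replace it with an empirical distribution. We aim slightly below the target, so that all rules remain safe with high probability. The lemmas of Section~\ref{sec:analysis} then apply unchanged, and errors do not accumulate over time.

Fix a rational $\eps\in(0,1/4)$. Algorithm~\ref{alg:sample} first multiplies $x$ by $1-\eps$. This preserves feasibility and makes every load at most $1-\eps$. Consequently $r_u\le m_u/\eps$ in \eqref{eq:caps}.

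\begin{algorithm}[H]
\caption{Sample-based rounding, with parameter $\eps$}\label{alg:sample}
\begin{algorithmic}[1]
\State Replace $x$ by $(1-\eps)x$.
\For{$t=1,\dots,n$}
\State Draw $N_t=\lceil\eps^{-4}\ln(2k(t+1)^3\,t!/\eps)\rceil$ independent samples of $F_t$ by simulating
\Statex \hspace{1.2cm}the stored rules for steps $1,\dots,t-1$. Let $\widehat\E$ denote the sample average.
\For{each type $j$ of $t$}
\State Define $U$, $m$, $r$ and $\beta$ by \eqref{eq:caps}, and let $\widehat g(S)=\widehat\E[\min\{\beta,\,r(S\cap F_t)\}]$.
\If{$\widehat g(S)\ge(c-\eps)\,m(S)$ for all $S\subseteq U$}\label{line:test}
\State Find $\mu$ and $\lambda\in[0,1]^U$ with $\lambda_u\,\E_{\prec\sim\mu}\widehat\E[\varphi_u^\prec(F_t)]=(c-\eps)\,m_u$ for all $u\in U$.
\State Store the rule $\varphi_u(F)=\lambda_u\,\E_{\prec\sim\mu}[\varphi_u^\prec(F)]$.
\Else
\State Store the rule $\varphi\equiv0$.
\EndIf
\EndFor
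\State Observe the type $j$ of $t$, and apply the rule for $(t,j)$ to the current free set.
\EndFor
\end{algorithmic}
\end{algorithm}

The function $\widehat g$ is nondecreasing, submodular and easy to evaluate. By Theorem~\ref{thm:polymatroid}, the test in Line~\ref{line:test} and the search that follows take polynomial time. Each stored rule is described by at most $n$ orders and $O(n)$ rational numbers. These numbers are computed from $x$, $p$, the parameters and the sampled sets, so their bit length does not compound from step to step. Hence the running time is polynomial in the input size and $1/\eps$.

\begin{lemma}\label{lem:sampling}
On input a feasible solution $x$ of \eqref{LP}, Algorithm~\ref{alg:sample} satisfies, for all $u,t,j$,
\[
\Pr[t\text{ has type }j\text{ and is matched to }u\text{ on arrival}]\ge(c-4\eps)\,x_{u,t,j}.
\]
\end{lemma}

\begin{proof}
Throughout the proof, $m$ and $r$ refer to the scaled solution. Condition on the rules stored before step $t$, and let $\E$ refer to the distribution of $F_t$ that they generate. Call step $t$ \emph{accurate} if
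\begin{equation}\label{eq:accurate}
\big|\widehat\E[\varphi_u^\prec(F_t)]-\E[\varphi_u^\prec(F_t)]\big|\le\eps\,m_u
\end{equation}
for every type $j$, every $u\in U$ and every order $\prec$ on $U$.

The variable $\varphi_u^\prec(F_t)/m_u$ lies in $[0,1/\eps]$. By Hoeffding's inequality, each instance of \eqref{eq:accurate} fails with probability at most $2\exp(-2N_t\eps^4)$. There are at most $k\cdot t\cdot t!$ instances, so step $t$ is inaccurate with probability at most $\eps/(t(t+1))$. Summing over $t$, all steps are accurate with probability at least $1-\eps$.

Fix samples for which all steps are accurate. We show by induction on $t$ that the rules at step $t$ satisfy
\begin{equation}\label{eq:window}
(c-2\eps)\,m_u\le\E[\varphi_u(F_t)]\le c\,m_u\qquad\text{for all }u\in U.
\end{equation}
By the induction hypothesis, all earlier rules are safe, so Lemma~\ref{lem:supply} gives $g(S)\ge c\,m(S)$. Choose an order in which the elements of $S$ come first. For this order,
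\[
\sum_{u\in S}\varphi_u^\prec(F)=\min\{\beta,\ r(S\cap F)\}.
\]
Summing \eqref{eq:accurate} over $u\in S$ therefore gives $\widehat g(S)\ge(c-\eps)\,m(S)$. So the test in Line~\ref{line:test} succeeds, and the stored rule has $\widehat\E[\varphi_u(F_t)]=(c-\eps)\,m_u$. Averaging \eqref{eq:accurate} over $\prec\sim\mu$ and using $\lambda_u\le1$ gives \eqref{eq:window}.

The types and coin flips of the actual run are independent of the samples. Accounting for the initial scaling and for the event that some step is inaccurate, the probability in the lemma is at least
\[
(1-\eps)^2(c-2\eps)\,x_{u,t,j}\ge(c-4\eps)\,x_{u,t,j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:general} and~\ref{thm:bipartite}]
Solve \eqref{LP} and run Algorithm~\ref{alg:sample} with parameter $\eps/4$, using the appropriate row of parameters. By Lemma~\ref{lem:sampling} and Observation~\ref{obs:relax}, the expected weight is at least $(c-\eps)\,\opton$.
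\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Give each vertex a single type of probability one. Any fractional matching then satisfies \eqref{eq:arrival} and \eqref{eq:online}. At step $t$, Algorithm~\ref{alg:sample} uses only the values on edges within $[t]$. It needs neither $n$ nor, in the bipartite case, the bipartition. Apply Lemma~\ref{lem:sampling} with parameter $\eps/4$.
\end{proof}

\section{Conclusion and Future Directions}\label{sec:conclusion}

For Bayesian matching with general vertex arrivals, efficient algorithms can beat $1/2$ against the optimal online algorithm in every graph. The proof needs no negative dependence. It rests on a single product bound for the probability that a set of vertices is fully matched.

We have not determined the best ratio. Against \eqref{LP}, and for online rounding, its supremum lies between $3/5$ and $2/3$. Reaching $2/3$ seems to require a stronger invariant. For many neighbors of load close to one, the right side of \eqref{eq:intro} tends to $c\,\e^{-1/2}$, so this bound certifies no ratio above $1/(1+\e^{-1/2})\approx0.622$. Going beyond $2/3$ would require a stronger relaxation, perhaps with online versions of the odd-set constraints.

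It is also natural to ask whether bipartite graphs with two arriving sides are any harder than those with one. Finally, ride pooling suggests a version in which groups of three or more are formed. There, one match correlates several vertices at once, and it would be interesting to find the right analogue of \eqref{eq:intro}.

\appendix

\section{Informative Examples and Observations}\label{app:examples}

\subsection{Positive Correlation is Unavoidable}

\begin{proof}[Proof of Observation~\ref{obs:correlation}]
Take a single edge whose weight is $1$ with probability $y$ and $0$ otherwise. An optimal LP solution puts mass $y$ on the first outcome and none on the second. Both vertices then have load $y$. They are both matched exactly when the edge is chosen, which has probability $cy$.

With $\rho=1-y$, the modified bound would state that $c(1-\rho)\le c(1-s\rho)^2$. For $\rho>0$, this means $2s\le1+s^2\rho$. Letting $\rho\to0$ gives $s\le1/2$.
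\end{proof}

\subsection{On the Gap of the LP}

\begin{proof}[Proof of Observation~\ref{obs:gap}]
Take a triangle with deterministic unit weights. Every matching has weight at most one, so $\opton=1$. Putting $1/2$ on each edge satisfies \eqref{eq:arrival}. It also satisfies \eqref{eq:online}, since $y_{1,2}=0$ and $y_{1,3}=y_{2,3}=1/2$. Its value is $3/2$, which is optimal because all loads are at most one.
\end{proof}

\section{Deferred Proofs}\label{app:deferred}

\subsection{Proof of Observation~\ref{obs:relax}}

Let $x_{u,t,j}$ be the probability that $t$ has type $j$ and the optimal online algorithm matches it to $u$ on arrival. The objective of \eqref{LP} then equals $\opton$. Constraint~\eqref{eq:arrival} holds because $t$ takes at most one neighbor. Vertex $u$ is free before step $t$ with probability exactly $1-y_{u,t}$. This event is determined before $t$ arrives, so it is independent of the type of $t$. This gives \eqref{eq:online}.\qed

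\subsection{Proof of Fact~\ref{fact:parameters}}

\emph{General parameters.} Here $s\theta=5/12$, and $\e^{5/12}\ge1+\frac5{12}+\frac{25}{288}>\frac32$. By convexity, $\e^{-5z/12}\le1-z/3$ on $[0,1]$. Hence
\[
B(z)\,(1-c\,\e^{-s\theta z})\ge\frac{3z}{2+z}\cdot\frac{2+z}{5}=cz .
\]

\emph{Bipartite parameters.} Put $\zeta=cz\in[0,c]$. The claim is $(1-c+\zeta)(1-c\,\e^{-\zeta})\ge\zeta$, which is equivalent to
\[
c\,(1-c+\zeta)\,\e^{-\zeta}\le1-c .
\]
The left side has derivative $c\,(c-\zeta)\,\e^{-\zeta}\ge0$, so it suffices to consider $\zeta=c$. There we need $\e^{c}\ge c/(1-c)$. For $c=0.659$,
\[
\e^c\ge\sum_{i=0}^6\frac{c^i}{i!}>1.9328>\frac{659}{341}.
\]
This proves the fact.\qed

\subsection{Proof of Claim~\ref{claim:numeric}}

We have $L=\ln z$, where
\[
z=\frac{(1+b)(2+b)}{6b}=1+\frac{(1-b)(2-b)}{6b}\ge1 .
\]
The standard inequality $\ln z\ge2(z-1)/(z+1)$, valid for $z\ge1$, gives
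\[
L\ge\frac{2(1-b)(2-b)}{b^2+9b+2}.
\]
The first bound of the claim follows from
\[
6(2-b)(1+b)-(b^2+9b+2)=(1-b)(10+7b)\ge0 .
\]
The second follows from
\[
36(1-b)(2-b)-(10-13b)(b^2+9b+2)=13b^3+(143b^2-172b+52)>0 ,
\]
where the quadratic is positive because its discriminant is $172^2-4\cdot143\cdot52=-160$.\qed

\end{document}
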